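\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\OO}{\mathrm{O}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\epsilon}
\newcommand{\Ord}{\mathcal{S}}
\newcommand{\dn}{{\downarrow}}
\newcommand{\up}{{\uparrow}}
\newcommand{\lo}{\mathrm{lo}}
\newcommand{\hi}{\mathrm{hi}}
\newcommand{\tin}{\theta^{\mathrm{in}}}
\newcommand{\tout}{\theta^{\mathrm{out}}}

\title{Optimal Searching of Ordered Structures in Polynomial Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the search for a key in a table whose entries respect a known partial order. Equivalently, the task is to identify an unknown ideal of a poset by membership queries. We give a deterministic polynomial-time algorithm that makes $\OO(\log N)$ queries, where $N$ is the number of ideals. If the width of the poset is $o(\log N)$, it makes $(1+o(1))\log N$ queries.

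At least $\log N$ queries are necessary. Linial and Saks proved in 1985 that $\OO(\log N)$ suffice, but their strategy relies on counting ideals, and the problem of attaining their bound efficiently had been solved only for special classes of posets. For arbitrary $n$-element posets, the previous polynomial-time guarantee could exceed the optimum by a factor of $\Theta(\log n)$.

The algorithm performs one weighted binary search in each chain of a chain partition, with weights given by a convex program. We bound the value of the program by an interval argument adapted from sorting under partial information. We also obtain a deterministic constant-factor approximation of $\log N$, and an efficient online learner with $\OO(\log N)$ mistakes for monotone Boolean functions on any poset.
\end{abstract}

\section{Introduction}

A table stores one number at each element of a known $n$-element poset $P$, and the numbers increase along the order. We wish to look up a key using as few comparisons as possible. Sorted arrays, heaps, and matrices with sorted rows and columns are all tables of this kind. Linial and Saks~\cite{LS85a} introduced the general problem under the name \emph{searching ordered structures}.

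Let $N$ be the number of ideals (downward closed subsets) of $P$. Every algorithm needs $\log N$ comparisons in the worst case.\footnote{Logarithms and entropies are in base two.} Linial and Saks~\cite{LS85b} proved that every poset has a \emph{central element}, one that belongs to a fraction of the ideals bounded away from $0$ and $1$. Hence $\OO(\log N)$ comparisons suffice. Their proof gives no efficient way to choose the comparisons, and computing $N$ is \#P-complete~\cite{PB83}. In 1986 Faigle, Lov\'asz, Schrader, and Tur\'an~\cite{FLST86} took up the problem of attaining the bound efficiently. They solved it for interval orders and series-parallel orders, and gave evidence that the general case might be hard.

We solve the problem for all posets. To our knowledge, the best previous polynomial-time guarantee in general was $\OO(w\log(1+n/w))$ comparisons, where $w$ is the width of $P$. It comes from a binary search in each of $w$ chains, and it can be as large as $\Theta(\log n\cdot\log N)$.

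Our starting point is the analysis of topological heapsort by Haeupler, Hlad\'ik, Iacono, Rozho\v{n}, Tarjan, and T\v{e}tek~\cite{HHIRTT25}, which uses a lemma of van der Hoog, Rotenberg, and Rutschmann~\cite{HRR25}. That analysis assigns to each item the interval of time during which it is available, and bounds the cost by the sum of the logarithms of the interval lengths. It then moves each item to a random point of its interval. Every outcome is a valid solution, so a large cost certifies that there are many solutions. We apply this idea to ideals, moving whole chains at random and combining such moves over many scales.

To state the results, put
\[
\Delta=w\log\frac{2\log N}{w}.
\]
Since $N\ge 2^w$, we have $w\le\Delta\le 2\log N$. If $w=o(\log N)$, then $\Delta=o(\log N)$.

\begin{theorem}\label{T:main}
There is a deterministic algorithm that searches any given poset in time polynomial in $n$. Its number of comparisons is at most $19\log N$, and also at most $\log N+\OO(\Delta)$.
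\end{theorem}

We have not tried to optimize the constant or the degree of the polynomial. When the same poset is searched many times, randomization lets us do all the expensive work in advance.

\begin{theorem}\label{T:fast}
After deterministic polynomial-time preprocessing of $P$, each search can be done by a Las Vegas algorithm with $\log N+\OO(\Delta)$ expected comparisons in $\OO(w^2+\log N)$ expected time.
\end{theorem}

\paragraph{Roadmap}
Section~\ref{S:prelim} restates the problem in terms of ideals and introduces our tools. Section~\ref{S:related} reviews earlier work. Section~\ref{S:window} presents the randomized algorithm, \emph{window search}, and proves Theorem~\ref{T:fast}. Section~\ref{S:lookahead} removes the randomness and proves Theorem~\ref{T:main}. Section~\ref{S:apps} gives three further consequences. Appendices~\ref{A:orders} and~\ref{A:weights} supply two subroutines, both built from standard methods.

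\section{Preliminaries}\label{S:prelim}

\subsection{Formulation in Terms of Ideals}

The elements whose entries are smaller than the key form an ideal $I$ of $P$. A comparison with the entry at $x$ answers the \emph{query} ``is $x\in I$?'' An algorithm that identifies $I$ must query every minimal element of $P\setminus I$. If the key is present, one of these elements holds it. Conversely, a search that reports the key absent must have determined $I$~\cite{LS85a}. From now on, therefore, the task is to identify an unknown ideal by queries.

A binary decision tree with $N$ leaves has average leaf depth at least $\log N$. Thus $\log N$ is a lower bound for Las Vegas algorithms as well as deterministic ones. An additional $\Omega(w)$ queries are sometimes needed. For example, $w$ unrelated two-element chains have $3^w$ ideals and require $2w$ queries.

For an element $x$ of a poset $Q$, let $\dn x=\{y:y\le x\}$ and $\up x=\{y:y\ge x\}$. After a query to $x$, the undecided elements form $Q\setminus\dn x$ if the answer is yes and $Q\setminus\up x$ if it is no. The number of ideals accordingly satisfies
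\begin{equation}\label{E:rec}
N(Q)=N(Q\setminus\dn x)+N(Q\setminus\up x),\qquad N(\emptyset)=1.
\end{equation}

\subsection{Chains and Weighted Binary Search}

By Dilworth's theorem, $P$ has a partition into $w$ chains $C_1,\dots,C_w$. We compute one by bipartite matching and keep it throughout. A subposet $Q\subseteq P$ inherits this partition, possibly with empty chains. When working in $Q$ we write $C_j$ for $C_j\cap Q$. For a set $A$ of indices, let $C_A=\bigcup_{i\in A}C_i$.

The \emph{position} of an ideal $I$ in chain $j$ is $t_j(I)=|I\cap C_j|$. The $w$ positions determine $I$. If $C_j=\{x_1<\dots<x_m\}$, a query to $x_s$ tests whether $t_j(I)\ge s$. We find positions by the method of Gilbert and Moore.

\begin{lemma}[\cite{GM59}]\label{L:GM}
Let $R$ be an interval of integers with positive weights $\pi(s)$ of total $\pi(R)$. In polynomial time one can build a search tree that identifies each $s\in R$ with at most $\log(\pi(R)/\pi(s))+2$ threshold tests.
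\end{lemma}

\subsection{Schedules and Their Sweeps}

A \emph{schedule} of $Q$ is a map $\theta:Q\to[0,1]$ such that $x\le y$ implies $\theta(x)\le\theta(y)$. The schedules form a convex polytope, the order polytope of $Q$. The \emph{sweep} of $\theta$ is the nested family of ideals $\{x:\theta(x)\le\tau\}$ for $\tau\in(0,1)$. We write $\E_\theta$ for the expectation over the ideal $I$ obtained from a uniformly random $\tau$. This ideal contains $x$ with probability $1-\theta(x)$.

A function $c$ on ideals is \emph{supermodular} if $c(I\cap J)+c(I\cup J)\ge c(I)+c(J)$ for all $I$ and $J$. The following fact is due to Lov\'asz~\cite{Lov83}.

\begin{lemma}\label{L:lovasz}
If $c$ is supermodular, then $\E_\theta\,c$ is a concave function of $\theta$.
\end{lemma}
\begin{proof}
Consider the distributions on ideals with $\Pr[x\in I]=1-\theta(x)$ for all $x$. The maximum of $\E\,c$ over them is concave in $\theta$, because distributions can be mixed. Among the maximizers, choose one that maximizes $\E|I|^2$. Its support is nested. Otherwise we could move mass from incomparable $I,J$ to $I\cap J,I\cup J$, which keeps the marginals, does not decrease $\E\,c$, and increases $\E|I|^2$. With nested support, $\Pr[X\subseteq I]=\min_{x\in X}\Pr[x\in I]$ for every nonempty $X$, so the marginals determine the distribution. It is therefore the distribution given by the sweep.
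\end{proof}

\section{Related Work}\label{S:related}

\paragraph{Searching ordered structures}
Linial and Saks~\cite{LS85a} analyzed products of chains and rooted forests. Their central element theorem~\cite{LS85b} gives about $3.73\log N$ queries on every poset if computation is free. Efficient strategies were found for interval and series-parallel orders~\cite{FLST86} and for two-dimensional orders~\cite{Ste87}. In all these classes ideals can be counted efficiently. Dubhashi, Mehlhorn, Ranjan, and Thiel~\cite{DMRT93} showed that a procedure for generating central elements yields one for approximately counting ideals. For general posets, approximating $N$ within a factor $1+\eps$ is equivalent to approximately counting independent sets in bipartite graphs~\cite{DGGJ04}. Our algorithm needs neither central elements nor such an accurate count.

Montanaro~\cite{Mon07} describes the chain-by-chain algorithm and studies quantum versions of the problem. He also discusses a different problem with a similar name, in which the unknown is a single marked element of the poset. We do not address that problem.

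\paragraph{Sorting under partial information}
The corresponding sorting problem has a parallel history. Fredman~\cite{Fre76} came within an additive linear term of the information-theoretic bound, using binary searches weighted by numbers of consistent solutions. Kahn and Saks~\cite{KS84} proved the bound tight up to a constant factor. Kahn and Kim~\cite{KK95} attained it in polynomial time by replacing the count with the optimum of a convex program. Faster algorithms followed~\cite{CFJJM13,HHIRTT25,HRR25}, as did work on antimatroids~\cite{Ber25} and on selection~\cite{Ber26}.

Theorem~\ref{T:main} is the analog for searching of the result of Kahn and Kim. We borrow their plan of using a computable substitute for the count, although our program is different. We use the substitute in Fredman's way. With exact counts, his method would give $\log N+2w$ queries. We do not know whether $\log N+\OO(w)$ can be achieved in polynomial time.

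\paragraph{Entropy bounds from random orders}
Revealing coordinates in random order is a standard way to bound the size of a set from above, as in Radhakrishnan's proof of Bregman's theorem~\cite{Rad97}. Palmer and P\'alv\"olgyi~\cite{PP20} bound the number of stable matchings by revealing an ideal one chain at a time, in random order. Window search reveals an ideal in the same way. Our analysis is a converse to such arguments: once positions are suitably weighted, the resulting upper bound on $\log N$ is nearly tight for every poset.

\section{Window Search and Its Efficiency}\label{S:window}

We describe the randomized algorithm in Section~\ref{S:window-alg} and bound its cost in Section~\ref{S:window-eff}. The definitions are given for an arbitrary subposet $Q\subseteq P$, since Section~\ref{S:lookahead} needs them in that generality.

\subsection{Window Search}\label{S:window-alg}

Suppose we know the positions of $I$ in a set $A$ of chains, and let $j\notin A$. Let $\lo(I)$ be the number of elements of $C_j$ that lie below some element of $I\cap C_A$. Let $\hi(I)$ be the number of elements of $C_j$ that lie above no element of $C_A\setminus I$. Then $t_j(I)$ belongs to the \emph{window}
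\[
R_{j,A}(I)=\{\lo(I),\dots,\hi(I)\}.
\]
Both endpoints depend only on $I\cap C_A$, and both are nondecreasing functions of this set.

An \emph{order} $\sigma$ is a permutation of the $w$ chains. Let $A(\sigma,j)$ be the set of chains that precede $j$ in $\sigma$. A \emph{weighting} $\pi$ gives a positive weight $\pi_j(s)$ to each position $s\in\{0,\dots,|C_j|\}$ of each chain $j$. The \emph{cost} of an ideal is
\[
c_{\sigma,\pi}(I)=\sum_{j=1}^w\log\frac{\pi_j\bigl(R_{j,A(\sigma,j)}(I)\bigr)}{\pi_j(t_j(I))}.
\]
Every term is nonnegative.

We would like to use a uniformly random order, with a separate weighting for each order. To keep the number of weightings polynomial, we use a small family that imitates a uniform order. Appendix~\ref{A:orders} constructs it.

\begin{lemma}\label{L:orders}
Let $\delta=1/(8\log(n+1))$. In time polynomial in $n$ one can construct a multiset $\Ord$ of orders such that, for every chain $j$ and every set $X$ of other chains,
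\[
\Bigl|\Pr_{\sigma\in\Ord}[A(\sigma,j)\cap X=\emptyset]-\frac1{|X|+1}\Bigr|\le\delta .
\]
\end{lemma}

For a uniform order this probability is exactly $1/(|X|+1)$. We fix one family $\Ord$ and use it for $P$ and all its subposets.

\begin{quote}
\textbf{Window search.} The input is a weighting $\pi^\sigma$ for each $\sigma\in\Ord$.
\begin{enumerate}
\item Choose $\sigma\in\Ord$ uniformly at random.
\item For each chain $j$ in the order $\sigma$, compute its window from the positions already found. Find $t_j(I)$ in the window by Lemma~\ref{L:GM}, with weights $\pi^\sigma_j$.
\end{enumerate}
\end{quote}

The algorithm is always correct, and it makes at most $c_{\sigma,\pi^\sigma}(I)+2w$ queries. To choose the weightings, define
\[
G_\sigma(\theta)=\inf_\pi\E_\theta\,c_{\sigma,\pi},
\qquad
V(Q)=\sup_\theta\ \E_{\sigma\in\Ord}\,G_\sigma(\theta),
\]
where $\theta$ ranges over the schedules of $Q$. We call $V(Q)$ the \emph{value} of $Q$. It is finite and nonnegative, and $V(\emptyset)=0$. The next lemma shows that it is the optimum of a convex program.

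\begin{lemma}\label{L:concave}
For all $\sigma$ and $\pi$, the function $\theta\mapsto\E_\theta\,c_{\sigma,\pi}$ is concave.
\end{lemma}
\begin{proof}
By Lemma~\ref{L:lovasz}, it suffices to show that the $j$th term of the cost is supermodular. The positions of $I\cap J$ and $I\cup J$ are those of $I$ and $J$ in some order, so the denominators cancel.

Let the windows of $I$ and $J$ be $[a,b]$ and $[a',b']$. Write $\wedge$ and $\vee$ for minimum and maximum. By definition, $\hi(I\cap J)=b\wedge b'$ and $\lo(I\cup J)=a\vee a'$. By monotonicity of the endpoints, the windows of $I\cap J$ and $I\cup J$ therefore contain $[a\wedge a',b\wedge b']$ and $[a\vee a',b\vee b']$, respectively. It remains to check that
\[
\pi_j([a,b])\,\pi_j([a',b'])\le\pi_j([a\wedge a',b\wedge b'])\,\pi_j([a\vee a',b\vee b']).
\]
The two sides are equal unless one window contains the other. In that case, let $v$ be the weight of the inner window, and let $u$ and $u'$ be the weights of the parts of the outer window to its left and right. The inequality reads $(u+v+u')v\le(u+v)(v+u')$, which is true.
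\end{proof}

Appendix~\ref{A:weights} solves the program by a gradient method, with the following result.

\begin{lemma}\label{L:compute}
Given $Q\subseteq P$ and $\eta\in(0,1]$, one can compute $V(Q)$ with additive error at most $\eta$, deterministically and in time polynomial in $n$ and $1/\eta$. In the same time one can compute weightings $\pi^\sigma$ such that $\E_{\sigma\in\Ord}\,c_{\sigma,\pi^\sigma}(I)\le V(Q)+\eta$ for every ideal $I$ of $Q$.
\end{lemma}

\subsection{Efficiency of Window Search}\label{S:window-eff}

The main step is to show that a poset of large value has many ideals.

\begin{theorem}\label{T:value}
For every $\eps\in(0,1/2]$,
\[
V(P)\le\frac{\log N}{(1-\eps)^2}+\frac{w}{1-\eps}\log\frac{9e}{\eps^2}+2w .
\]
In particular, $V(P)\le16\log N$ and $V(P)\le\log N+\OO(\Delta)$.
\end{theorem}

Fix a schedule $\theta$. We first bound the cost in terms of interval lengths. Let $C_j=\{x_1<\dots<x_m\}$ and $j\notin A$. For $x\in C_j$, put
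\begin{align*}
\alpha(x)&=\max\bigl(\{0\}\cup\{\theta(y):y\in C_A,\ y<x\}\bigr),\\
\beta(x)&=\min\bigl(\{1\}\cup\{\theta(y):y\in C_A,\ y>x\}\bigr).
\end{align*}
During the sweep, the chains of $A$ leave $x$ undecided exactly when $\alpha(x)\le\tau<\beta(x)$. We have $\alpha\le\theta\le\beta$, and all three functions are nondecreasing along $C_j$. Add a sentinel $x_0$, at which $\alpha$, $\beta$, and every schedule are $0$, and a sentinel $x_{m+1}$, at which they are all $1$. For $0\le s\le m$, let
\[
p_s=\theta(x_{s+1})-\theta(x_s),\qquad \rho_s=\beta(x_{s+1})-\alpha(x_s).
\]
For the ideal $I$ of the sweep at time $\tau$, the definition of a window gives
\begin{equation}\label{E:window}
s\in R_{j,A}(I)\iff\alpha(x_s)\le\tau<\beta(x_{s+1}).
\end{equation}
So $s$ is the position with probability $p_s$, and it lies in the window with probability $\rho_s\ge p_s$. Define
\[
f(j,A)=\sum_{s:\,p_s>0}p_s\log\frac{\rho_s}{p_s}.
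\]
This quantity is nonnegative, and it does not increase when $A$ grows.

\begin{lemma}\label{L:cost-intervals}
For every order $\sigma$, we have $G_\sigma(\theta)\le\sum_jf(j,A(\sigma,j))$.
\end{lemma}
\begin{proof}
For chain $j$, take $A=A(\sigma,j)$. Set $\pi_j(s)=p_s/\rho_s$ if $p_s>0$, and $\pi_j(s)=\zeta>0$ otherwise. Then $\E_\theta\log(1/\pi_j(t_j))=f(j,A)$. The expected weight of the window is $\sum_s\rho_s\pi_j(s)\le1+n\zeta$, so by Jensen's inequality its expected logarithm is at most $\log(1+n\zeta)$. Sum over $j$ and let $\zeta\to0$.
\end{proof}

The next lemma is our counterpart of the interval lemma of~\cite{HHIRTT25,HRR25}. The intervals of a chain depend on which other chains are taken into account, so we move the chains in batches. Each batch produces its own random schedule, and we average these schedules with $\theta$.

\begin{lemma}\label{L:interval}
Partition the chain indices into batches $B_1,\dots,B_k$. Let $\lambda_1,\dots,\lambda_k$ be positive numbers with sum at most $\eps\le1/2$. For $j\in B_a$, let $A_j=(B_1\cup\dots\cup B_a)\setminus\{j\}$. Then
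\[
\sum_{j=1}^wf(j,A_j)\le\frac{\log N}{1-\eps}+\sum_{a=1}^k|B_a|\log\frac9{\lambda_a}.
\]
\end{lemma}
\begin{proof}
On each chain $C_j$, define $\alpha$ and $\beta$ with respect to $A_j$. Choose $\xi_1,\dots,\xi_w$ and $\tau$ independently and uniformly from $(0,1)$.

\emph{A random ideal.}
For each $a$, let $U_a$ be the union of the chains in the first $a$ batches, and let $U_0=\emptyset$. Define $z_a$ on $U_a$ by setting $z_a=\theta$ on $U_{a-1}$ and
\[
z_a(x)=\tfrac12\bigl(\theta(x)+(1-\xi_j)\alpha(x)+\xi_j\beta(x)\bigr)
\qquad\text{for }x\in C_j,\ j\in B_a.
\]
This map is nondecreasing along each chain. Suppose $x<y$ lie in different chains of $U_a$. Either $z_a(x)=\theta(x)$, or $x$ is in batch $a$ and $\beta(x)\le\theta(y)$. In both cases $z_a(x)\le(\theta(x)+\theta(y))/2$. Symmetrically, $z_a(y)\ge(\theta(x)+\theta(y))/2$. Hence $z_a$ is a schedule of $U_a$. Extend it to a schedule of $P$ by
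\[
z_a(x)=\max\bigl(\{0\}\cup\{z_a(y):y\in U_a,\ y\le x\}\bigr).
\]
The convex combination
\[
z=\Bigl(1-\sum_a\lambda_a\Bigr)\theta+\sum_a\lambda_az_a
\]
is again a schedule. So $J=\{x:z(x)\le\tau\}$ is an ideal, and its entropy $H(J)$ is at most $\log N$.

Let $T_j=t_j(J)$, and let $\xi_{-j}$ denote all the $\xi_i$ with $i\ne j$. If $j\in B_a$, then $\xi_j$ affects only $z_a$, and within $U_a$ it affects only the values on $C_j$. Hence each $T_i$ with $i\in A_j$ is a function of $\tau$ and $\xi_{-j}$. Applying the chain rule batch by batch, we get
\begin{equation}\label{E:chain}
\log N\ge H(T_1,\dots,T_w)\ge\sum_jH(T_j\mid\tau,\xi_{-j}).
\end{equation}

\emph{The entropy of one position.}
Let $j\in B_a$ and $\lambda=\lambda_a$, and fix any value of $\xi_{-j}$. Put $\ell_s=\beta(x_s)-\alpha(x_s)$. Then $z(x_s)$ is an affine function of $\xi_j$ with slope $\lambda\ell_s/2$. The gap $z(x_{s+1})-z(x_s)$ is also affine in $\xi_j$, and it is always at least $(1-\eps)p_s$. Its mean is $q_s=\Pr[T_j=s]$. It follows that $q_s\ge(1-\eps)p_s$, and that the gap never exceeds $2q_s$.

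Let $r_s(\tau)=\Pr[T_j=s\mid\tau]$. The event $T_j=s$ means that $z(x_s)\le\tau<z(x_{s+1})$. It forces $z(x_s)$ into $[\tau-2q_s,\tau]$ and $z(x_{s+1})$ into $[\tau,\tau+2q_s]$. Since $\xi_j$ is uniform, both $r_s(\tau)\ell_s$ and $r_s(\tau)\ell_{s+1}$ are at most $4q_s/\lambda$. We also have $\rho_s\le p_s+\ell_s+\ell_{s+1}$ and $p_s\le2q_s\le q_s/\lambda$. Therefore
\[
r_s(\tau)\,\rho_s\le9q_s/\lambda .
\]
Write $\log^+u=\max\{0,\log u\}$. Using $r_s(\tau)\le1$ and $\E_\tau r_s(\tau)=q_s$, we obtain
\begin{align*}
H(T_j\mid\tau)
&=\sum_s\E_\tau\Bigl[r_s(\tau)\log\frac1{r_s(\tau)}\Bigr]
\ge\sum_{s:\,p_s>0}q_s\log^+\frac{\lambda\rho_s}{9q_s}
\ge(1-\eps)\sum_{s:\,p_s>0}p_s\log\frac{\lambda\rho_s}{9q_s}\\
&=(1-\eps)\Bigl(f(j,A_j)-\log\frac9\lambda+\sum_{s:\,p_s>0}p_s\log\frac{p_s}{q_s}\Bigr).
\end{align*}
The last sum is a relative entropy, so it is nonnegative. Average over $\xi_{-j}$ and substitute into~\eqref{E:chain}.
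\end{proof}

In Lemma~\ref{L:interval} a chain is constrained by its whole batch, whereas in window search it is constrained only by its predecessors. For a random order and slowly growing batches, the difference is small.

\begin{lemma}\label{L:uniform}
If $\sigma$ is a uniformly random order and $\eps\in(0,1/2]$, then
\[
\E_\sigma\sum_jf(j,A(\sigma,j))\le\frac{\log N}{(1-\eps)^2}+\frac w{1-\eps}\log\frac{9e}{\eps^2}.
\]
\end{lemma}
\begin{proof}
Generate $\sigma$ by sorting independent uniform numbers $u_1,\dots,u_w\in(0,1]$ in increasing order. Let $f_j(u)$ be the expectation of $f(j,A)$ when $A$ contains each other chain independently with probability $u$. Then $f_j$ is nonnegative and nonincreasing, and $\E_\sigma f(j,A(\sigma,j))=\int_0^1f_j(u)\,du$.

Say that chain $j$ has \emph{level} $i\ge0$ if $(1-\eps)^{i+1}<u_j\le(1-\eps)^i$. Take the nonempty levels as batches, in decreasing order of $i$. Give level $i$ the coefficient $\lambda=\eps^2(1-\eps)^i$. These coefficients sum to at most $\eps$. If $j$ has level $i$, then $A_j$ consists of the other chains whose numbers are at most $(1-\eps)^i$. Hence
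\[
\E f(j,A_j)=\sum_{i\ge0}\eps(1-\eps)^if_j\bigl((1-\eps)^i\bigr)
\ge(1-\eps)\sum_{i\ge0}\eps(1-\eps)^if_j\bigl((1-\eps)^{i+1}\bigr)
\ge(1-\eps)\int_0^1f_j(u)\,du.
\]
The coefficient of the batch containing $j$ is at least $\eps^2u_j$, and $\E\log(1/u_j)=\log e$. Taking expectations in Lemma~\ref{L:interval} gives the claim.
\end{proof}

\begin{lemma}\label{L:transfer}
For each $j$, the expectation of $f(j,A(\sigma,j))$ over $\sigma\in\Ord$ exceeds its expectation over a uniform order by at most $2$.
\end{lemma}
\begin{proof}
Fix $s$ with $p_s>0$. Write $\rho_s=p_s+a+b$, where $a=\theta(x_s)-\alpha(x_s)$ and $b=\beta(x_{s+1})-\theta(x_{s+1})$ depend on $A=A(\sigma,j)$. Let $\mu=\max\{p_s,a,b\}$. Then $\mu\le\rho_s\le3\mu$, and
\[
\log\frac\mu{p_s}=\log e\int_{p_s}^1\mathbf1[a>r\text{ or }b>r]\,\frac{dr}r .
\]
The event $a>r$ is impossible if $\theta(x_s)\le r$. Otherwise it says that $A\cap X=\emptyset$, where $X$ is the set of other chains containing some $y<x_s$ with $\theta(y)\ge\theta(x_s)-r$. Likewise, the event $b>r$ and the intersection of the two events are each impossible or of this form. By inclusion--exclusion and Lemma~\ref{L:orders}, the probability of their union differs by at most $3\delta$ between the two distributions. So the expectation of $\log(\rho_s/p_s)$ grows by at most $\log3+3\delta\log(1/p_s)$. Multiplying by $p_s$ and summing over $s$ gives at most $\log3+3\delta\log(n+1)<2$.
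\end{proof}

Since $\theta$ was arbitrary, Lemmas~\ref{L:cost-intervals}, \ref{L:uniform}, and~\ref{L:transfer} give the first inequality of Theorem~\ref{T:value}. For $\eps=1/4$ it yields $V(P)\le2\log N+14w\le16\log N$. For $\eps=w/(2\log N)$, using $(1-\eps)^{-2}\le1+6\eps$, it yields $V(P)\le\log N+15w+4\Delta$. This proves Theorem~\ref{T:value}.

To prove Theorem~\ref{T:fast}, compute the weightings of Lemma~\ref{L:compute} for $P$ with $\eta=1$. On every ideal, window search then makes at most $V(P)+1+2w=\log N+\OO(\Delta)$ queries in expectation. During preprocessing, build the search tree for each order in $\Ord$, each chain, and each interval of positions. Also tabulate $R_{j,\{i\}}$ for each pair of chains $i,j$ and each position in $i$. The window $R_{j,A}$ is the intersection of the windows $R_{j,\{i\}}$ over $i\in A$, so it can be found in $\OO(w)$ time. A search thus takes $\OO(w^2)$ time plus constant time per query.

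\section{Searching with Lookahead}\label{S:lookahead}

Window search is efficient on average over $\Ord$, but a good order for one ideal may be bad for another. Our deterministic algorithm uses $\Ord$ only to define the value. Before searching a chain, it evaluates the poset that each possible position would leave behind. Put $Z(Q)=2^{V(Q)}$.

\begin{quote}
\textbf{Search with lookahead.} Start with $Q=P$. For $j=1,\dots,w$, do the following.
\begin{enumerate}
\item Let $x_1<\dots<x_m$ be the elements of chain $j$ in $Q$. For $0\le s\le m$, let $Q_s=Q\setminus(\dn x_s\cup\up x_{s+1})$, where $\dn x_0=\up x_{m+1}=\emptyset$.
\item Use Lemma~\ref{L:compute} to compute numbers $Z_s$ with $Z(Q_s)\le Z_s\le2Z(Q_s)$.
\item Find $s=|I\cap\{x_1,\dots,x_m\}|$ by Lemma~\ref{L:GM}, with weights $Z_0,\dots,Z_m$.
\item Record that $\dn x_s$ is inside $I$ and $\up x_{s+1}$ is outside $I$. Replace $Q$ by $Q_s$.
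\end{enumerate}
\end{quote}

Every element removed from $Q$ is classified correctly, and iteration $j$ removes what remains of chain $j$. So the algorithm identifies $I$, and it runs in polynomial time. To bound its queries, we prove that $Z$ satisfies one half of recurrence~\eqref{E:rec}, with no error term.

\begin{theorem}\label{T:super}
For every $Q\subseteq P$ and $x\in Q$, we have $Z(Q)\ge Z(Q\setminus\dn x)+Z(Q\setminus\up x)$.
\end{theorem}

The proof takes three lemmas. Fix $Q$ and an order $\sigma$. For these lemmas, number the chains in the order $\sigma$, and write $R_j$ for $R_{j,\{1,\dots,j-1\}}$. Call a schedule $\theta$ \emph{strict} if its values lie in $(0,1)$ and $x<y$ implies $\theta(x)<\theta(y)$. The first lemma is an instance of matrix scaling.

\begin{lemma}\label{L:stationary}
If $\theta^*$ is strict, then some weighting $\pi$ attains $G_\sigma(\theta^*)$. For any such $\pi$ and any $j$, draw $I$ from the sweep of $\theta^*$, and then draw $s\in R_j(I)$ with probability proportional to $\pi_j(s)$. Then $s$ has the same distribution as $t_j(I)$.
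\end{lemma}
\begin{proof}
The $j$th term of the cost depends only on $\pi_j$ and is invariant under scaling, so assume $\pi_j(0)=1$. Let $1\le i\le m$. Strictness gives $\alpha(x_i)<\theta^*(x_i)<\beta(x_i)$. By~\eqref{E:window}, the window contains both $i-1$ and $i$ for all $\tau$ near $\theta^*(x_i)$. The position is $i-1$ just before that time and $i$ just after it. The expectation of the $j$th term is therefore at least a positive constant times $|\log\pi_j(i)-\log\pi_j(i-1)|$. Its sublevel sets are thus compact, and its minimum is attained. At a minimum, the derivative with respect to each $\log\pi_j(i)$ vanishes. That derivative equals
\[
\E_{\theta^*}\Bigl[\frac{\pi_j(i)\,\mathbf1[i\in R_j]}{\pi_j(R_j)}\Bigr]-\Pr[t_j=i]=\Pr[s=i]-\Pr[t_j=i].\qedhere
\]
\end{proof}

For $U\subseteq Q$, a \emph{score on $U$} is a function of the form $\nu(I)=\kappa+\sum_{y\in I\cap U}\kappa_y$, where $\kappa$ is real and all $\kappa_y\ge0$. When only two sweeps matter, any monotone function can be replaced by a score.

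\begin{lemma}\label{L:sandwich}
Let $h$ be a real function on ideals such that $I\cap U\subseteq J\cap U$ implies $h(I)\le h(J)$. For any schedules $\theta$ and $\theta^*$, there is a score $\hat h$ on $U$ with $\hat h\ge h$ on the sweep of $\theta$ and $\hat h\le h$ on the sweep of $\theta^*$.
\end{lemma}
\begin{proof}
The function $h$ is a constant plus a nonnegative combination of the indicators of its upper level sets. Each indicator satisfies the hypothesis, so we may assume that $h$ takes values in $\{0,1\}$. If $h=0$ throughout the sweep of $\theta$, take $\hat h=0$. If $h=1$ throughout the sweep of $\theta^*$, take $\hat h=1$. Otherwise, let $I$ be the smallest ideal in the sweep of $\theta$ with $h(I)=1$, and let $J$ be the largest ideal in the sweep of $\theta^*$ with $h(J)=0$. By hypothesis, some $y\in I\cap U$ is not in $J$. Let $\hat h$ be the indicator of containing $y$. It is $1$ on all supersets of $I$ and $0$ on all subsets of $J$, as required.
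\end{proof}

We now show that learning an answer of probability $q$ lets us save $\log(1/q)$ in cost. To do so we adjust the weights one chain at a time, from last to first.

\begin{lemma}\label{L:tilt}
Let $\theta^*$ be strict, let $\pi$ attain $G_\sigma(\theta^*)$, and let $\theta$ be any schedule.
\begin{enumerate}
\item[(a)] If $\theta(x)=0$, then $G_\sigma(\theta)\le\E_\theta\,c_{\sigma,\pi}+\log(1-\theta^*(x))$.
\item[(b)] If $\theta(x)=1$, then $G_\sigma(\theta)\le\E_\theta\,c_{\sigma,\pi}+\log\theta^*(x)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Reversing the partial order, complementing ideals, and replacing each schedule by one minus itself reflects all positions and windows, and preserves costs. This exchanges (a) and (b), so we prove only (a).

Let $K>0$. We construct a weighting $\pi'$ and functions $\nu_w,\dots,\nu_0$, where $\nu_j$ is a score on $C_1\cup\dots\cup C_j$. Begin with $\nu_w(I)=-K+K\cdot\mathbf1[x\in I]$. Given $\nu_j$, let $U=C_1\cup\dots\cup C_{j-1}$ and write
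\[
\nu_j(I)=\nu'(I)+\phi(t_j(I)),
\]
where $\nu'$ is a score on $U$ and $\phi$ is nondecreasing. Define
\[
\pi'_j(s)=\pi_j(s)\,2^{\phi(s)},\qquad h(I)=\log\frac{\pi'_j(R_j(I))}{\pi_j(R_j(I))}.
\]
Thus $2^{h(I)}$ is the $\pi_j$-weighted average of $2^\phi$ over the window. Since $\phi$ is nondecreasing, this average does not decrease when either endpoint of the window increases. So $h$ satisfies the hypothesis of Lemma~\ref{L:sandwich}. Let $\hat h$ be the score given by that lemma, and set $\nu_{j-1}=\nu'+\hat h$.

Replacing $\pi_j$ by $\pi'_j$ adds $h-\phi(t_j)$ to the cost. On the sweep of $\theta$, this is at most $\hat h-\phi(t_j)=\nu_{j-1}-\nu_j$. On that sweep $\nu_w=0$, and $\nu_0$ is a constant. Summing over $j$ gives
\begin{equation}\label{E:tilt}
G_\sigma(\theta)\le\E_\theta\,c_{\sigma,\pi'}\le\E_\theta\,c_{\sigma,\pi}+\nu_0 .
\end{equation}

It remains to bound $\nu_0$. Consider step $j$, and draw $I$ and $s$ as in Lemma~\ref{L:stationary}. Put $X=2^{\nu'(I)}$, $Y=2^{\phi(t_j(I))}$, and $Y'=2^{\phi(s)}$. By that lemma, $Y'$ has the same distribution as $Y$. Both $X$ and $Y$ are nondecreasing functions of the sweep time. Hence for all $a$ and $b$,
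\[
\Pr[X>a,\,Y'>b]\le\min\{\Pr[X>a],\Pr[Y>b]\}=\Pr[X>a,\,Y>b].
\]
Integrating over $a,b>0$ gives $\E[XY']\le\E[XY]$. Since $\hat h\le h$ on the sweep of $\theta^*$,
\[
\E_{\theta^*}2^{\nu_{j-1}}\le\E_{\theta^*}2^{\nu'+h}=\E[XY']\le\E[XY]=\E_{\theta^*}2^{\nu_j}.
\]
It follows that $2^{\nu_0}\le\E_{\theta^*}2^{\nu_w}\le1-\theta^*(x)+2^{-K}$. Substitute this into~\eqref{E:tilt} and let $K\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:super}]
Take any schedule of $Q\setminus\dn x$, and extend it by $0$ on $\dn x$ to a schedule $\tin$ of $Q$. This extension does not decrease $G_\sigma$. To see this, let $d=|C_j\cap\dn x|$, and pass from an ideal $I$ of $Q\setminus\dn x$ to the ideal $I\cup\dn x$ of $Q$. The position in chain $j$ and the upper end of its window grow by exactly $d$, and the lower end grows by at most $d$. So every weighting of $Q$ restricts, after a shift by $d$, to a weighting of $Q\setminus\dn x$ with no greater cost. Symmetrically, take any schedule of $Q\setminus\up x$ and extend it by $1$ on $\up x$ to a schedule $\tout$. This does not decrease $G_\sigma$ either.

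Let $\theta^\circ$ be any strict schedule of $Q$, and let $\gamma,\eta\in(0,1)$. The schedule
\[
\theta^*=(1-\eta)\bigl(\gamma\tin+(1-\gamma)\tout\bigr)+\eta\theta^\circ
\]
is strict. For $\sigma\in\Ord$, let $\pi$ attain $G_\sigma(\theta^*)$. Lemma~\ref{L:concave}, nonnegativity of the cost, and Lemma~\ref{L:tilt} give
\begin{align*}
\frac{G_\sigma(\theta^*)}{1-\eta}
&\ge\gamma\,\E_{\tin}c_{\sigma,\pi}+(1-\gamma)\,\E_{\tout}c_{\sigma,\pi}\\
&\ge\gamma\bigl(G_\sigma(\tin)-\log(1-\theta^*(x))\bigr)+(1-\gamma)\bigl(G_\sigma(\tout)-\log\theta^*(x)\bigr).
\end{align*}
Average over $\sigma\in\Ord$. The left side becomes at most $V(Q)/(1-\eta)$. Let $\eta\to0$, so that $\theta^*(x)\to1-\gamma$, and then take suprema over the two initial schedules. We obtain
\[
V(Q)\ge\gamma\log\frac{Z(Q\setminus\dn x)}\gamma+(1-\gamma)\log\frac{Z(Q\setminus\up x)}{1-\gamma}.
\]
The choice $\gamma=Z(Q\setminus\dn x)/\bigl(Z(Q\setminus\dn x)+Z(Q\setminus\up x)\bigr)$ proves the theorem.
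\end{proof}

We can now count the queries of search with lookahead. Consider one iteration. For $0\le s<m$, Theorem~\ref{T:super} applied to the element $x_{s+1}$ of $Q\setminus\dn x_s$ gives
\[
Z(Q\setminus\dn x_s)\ge Z(Q\setminus\dn x_{s+1})+Z(Q_s).
\]
Since $Q\setminus\dn x_m=Q_m$, these inequalities sum to $Z(Q)\ge\sum_{s=0}^mZ(Q_s)$. The weights $Z_s$ therefore total at most $2Z(Q)$. By Lemma~\ref{L:GM}, an iteration with outcome $s$ makes at most
\[
\log\frac{2Z(Q)}{Z(Q_s)}+2=V(Q)-V(Q_s)+3
\]
queries. Over the $w$ iterations these bounds telescope to $V(P)+3w$. By Theorem~\ref{T:value}, this is at most $19\log N$ and at most $\log N+\OO(\Delta)$. Theorem~\ref{T:main} follows.

\section{Counting, Predicting, and Sorting}\label{S:apps}

We first observe that the value estimates the information-theoretic bound itself.

\begin{theorem}\label{T:count}
In deterministic polynomial time one can compute a number $L$ such that $\log N\le L\le\log N+\OO(\Delta)$. In particular, $L$ approximates $\log N$ within a constant factor, and within a factor $1+o(1)$ if $w=o(\log N)$.
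\end{theorem}
\begin{proof}
Since $Z(\emptyset)=1$, recurrence~\eqref{E:rec} and Theorem~\ref{T:super} give $Z(Q)\ge N(Q)$ by induction on $|Q|$. By Lemma~\ref{L:compute} we can compute $L\in[V(P),V(P)+1]$. Now apply Theorem~\ref{T:value}.
\end{proof}

Theorem~\ref{T:super} holds for every element $x$, so it is useful even when an adversary chooses the elements. In the mistake-bound model~\cite{Lit88}, elements arrive in an arbitrary order. The learner predicts whether each one belongs to an unknown ideal, and is then told the answer. The halving algorithm makes at most $\log N$ mistakes, but it counts ideals. We can run it with $Z$ instead.

\begin{theorem}\label{T:online}
Ideals of $P$, or equivalently monotone Boolean functions on $P$, can be learned online in deterministic polynomial time with at most $\log N+\OO(\Delta)$ mistakes.
\end{theorem}
\begin{proof}
Maintain the poset $Q$ of undecided elements. Elements outside $Q$ are predicted correctly. For $x\in Q$, estimate $V(Q\setminus\dn x)$ and $V(Q\setminus\up x)$ within $1/(2n)$, and predict the answer with the larger estimate. By Theorem~\ref{T:super}, $V(Q)$ never increases. A mistake divides $Z(Q)$ by at least $1+2^{-1/n}\ge2^{1-1/n}$. The number $k$ of mistakes thus satisfies $k(1-1/n)\le V(P)$. Since $k\le n$, we get $k\le V(P)+1$.
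\end{proof}

This is optimal up to a constant factor. An adversary who always presents a central element of $Q$ and contradicts the prediction forces $\Omega(\log N)$ mistakes on any deterministic learner.

Finally, suppose that $P$ itself is unknown, and that a comparison reveals whether and how two elements are related. Central elements give a way to determine $P$ with $\OO(n\log N)$ comparisons~\cite{FT88,DMRT93}. Theorem~\ref{T:main} achieves this bound in polynomial time. Insert the elements one at a time. Among those already inserted, the ones below the new element form an ideal, and so do the ones not above it. Two searches find these ideals. Each costs $\OO(\log N)$ comparisons, because ideals correspond to antichains and so no subposet of $P$ has more than $N$ ideals.

\appendix

\section{A Small Family of Orders}\label{A:orders}

We prove Lemma~\ref{L:orders} by the reduction of Saks, Srinivasan, Zhou, and Zuckerman~\cite{SSZZ00} to combinatorial rectangles. A \emph{rectangle} in $\{1,\dots,M\}^w$ is a product of $w$ subsets of $\{1,\dots,M\}$. Lu~\cite{Lu02} gives an explicit generator that maps
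\[
\OO\bigl(\log M+\log w+\log^{3/2}(1/\zeta)\bigr)
\]
uniform bits to a point of $\{1,\dots,M\}^w$, such that the probability of every rectangle is within $\zeta$ of its probability under the uniform distribution.

Let $M$ be the least power of two that is at least $2/\delta$, and let $\zeta=1/M^2$. Since $M=\OO(\log(n+1))$, the seed has $\OO(\log(n+1))$ bits, and we can list all outputs in polynomial time. For each output $v$, put into $\Ord$ the order that sorts the chains by increasing $v_j$, breaking ties by index.

The event that $j$ precedes all of $X$ is a disjoint union of $M$ rectangles, one for each value of $v_j$. Its probability is thus within $M\zeta=1/M$ of its probability for a uniform $v$. The latter lies between
\[
\frac1M\sum_{i=0}^{M-1}\Bigl(\frac iM\Bigr)^{|X|}
\qquad\text{and}\qquad
\frac1M\sum_{i=1}^{M}\Bigl(\frac iM\Bigr)^{|X|}.
\]
These are the lower and upper Riemann sums of $\int_0^1u^{|X|}\,du=1/(|X|+1)$, and they differ by at most $1/M$. The total error is at most $2/M\le\delta$.\qed

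\section{Computing the Value and the Weights}\label{A:weights}

We prove Lemma~\ref{L:compute} by bounding the weights and then solving a saddle-point problem.

\paragraph{Bounding the weights}
Let $K=\lceil\log(4n^2/\eta)\rceil$. Given a weighting, sort the numbers $\log\pi_j(s)$ for each chain $j$. Shrink to $K$ every gap between consecutive numbers that exceeds $K$, and shift so that the smallest number is $0$. All the numbers now lie in $[0,nK]$. A ratio $\pi_j(s')/\pi_j(s)$ either does not increase or ends up at most $2^{-K}$. So each term of the cost grows by at most $\log(1+n2^{-K})\le2n2^{-K}$, and the cost of every ideal grows by at most $\eta/2$.

Let $y$ be the vector of the numbers $\log\pi^\sigma_j(s)$ over all $\sigma\in\Ord$, $j$, and $s$. Let $Y$ be the box in which each coordinate lies in $[0,nK]$, and define
\[
\Phi(\theta,y)=\E_{\sigma\in\Ord}\,\E_\theta\,c_{\sigma,\pi^\sigma},
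\qquad
V'=\max_\theta\min_{y\in Y}\Phi(\theta,y).
\]
Different orders have separate variables, so $V(Q)\le V'\le V(Q)+\eta/2$.

\paragraph{Solving the saddle-point problem}
The function $\Phi$ is concave in $\theta$ by Lemma~\ref{L:concave}. It is convex in $y$, since each term of the cost is the logarithm of a sum of exponentials minus a linear function.

Its value and gradients can be computed in polynomial time. List the elements of $Q$ as $v_1,\dots,v_{|Q|}$ by increasing $\theta$, breaking ties by a linear extension, and let $I_i=\{v_1,\dots,v_i\}$. For any function $c$ on ideals,
\[
\E_\theta\,c=c(\emptyset)+\sum_i(1-\theta(v_i))\bigl(c(I_i)-c(I_{i-1})\bigr).
\]
This affine formula is valid on a full-dimensional simplex of schedules containing $\theta$. By concavity, its coefficients give a supergradient of $\Phi$ in $\theta$. They are polynomially bounded, since all costs on $Y$ are at most $w(nK+\log(n+1))$. The partial derivatives of $\Phi$ in $y$ lie in $[-1,1]$.

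We use the following standard guarantee~\cite[Section~5.2]{Bub15}. Suppose a concave--convex function is defined on a product of compact convex sets of diameter at most $D$, and the supplied super- and subgradients have norm at most $B$. After $T$ steps of projected gradient ascent--descent, the average $(\bar\theta,\bar y)$ of the iterates satisfies
\[
\max_\theta\Phi(\theta,\bar y)-\min_{y\in Y}\Phi(\bar\theta,y)=\OO(BD/\sqrt T).
\]
Here $B$, $D$, and the dimension are polynomial in $n$ and $1/\eta$, so polynomially many steps make the gap at most $\eta/4$. Projection onto $Y$ is immediate, and projection onto the order polytope is a convex quadratic program. The guarantee tolerates sufficiently small inverse-polynomial errors in the gradients and iterates. We may therefore round each iterate down to a fine grid, which preserves the property of being a schedule and keeps all numbers short.

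Both $\Phi(\bar\theta,\bar y)$ and $\max_\theta\Phi(\theta,\bar y)$ are within $\eta/4$ of $V'$. The first gives the required estimate of $V(Q)$. For the weightings, note that any ideal $I$ is the only member of the sweep of the schedule that is $0$ on $I$ and $1$ elsewhere. Hence the weightings given by $\bar y$ satisfy
\[
\E_{\sigma\in\Ord}\,c_{\sigma,\pi^\sigma}(I)\le\max_\theta\Phi(\theta,\bar y)\le V(Q)+3\eta/4 .
\]
The remaining $\eta/4$ covers rounding the estimate and the weights to rational numbers.\qed

\end{document}
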